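\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prp}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{crl}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[lemma]{Definition}

\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\rs}{\mathord{\upharpoonright}}
\newcommand{\dom}{\operatorname{dom}}

\title{There may be a least ultrafilter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03E35, 03E05, 54D80}
\keywords{Rudin--Keisler order, selective ultrafilter, ultrapower, countable support iteration}

\begin{document}

\begin{abstract}
We build a model of $\mathsf{ZFC}$ in which one selective ultrafilter is a Rudin--Keisler image of every non-principal ultrafilter. It follows that $\mathsf{ZFC}$ does not decide whether some ultrafilter on $\omega$ is Rudin--Keisler comparable with all the others, which settles a problem of Hindman. In the same model the full structure on the natural numbers has a proper elementary extension that embeds into every other one.
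\end{abstract}

\maketitle

\section{Introduction.}

Ultrafilters are non-principal and live on $\omega$, unless we say otherwise. For a function $g$ we put $g(\W)=\{A:g^{-1}[A]\in\W\}$, and $\U\leq_{RK}\W$ means that $\U=g(\W)$ for some $g$.

How much diversity among ultrafilters does $\mathsf{ZFC}$ guarantee? For the Tukey order this is Isbell's problem \cite{Is}. Cancino-Manr\'iquez and Zapletal \cite{CZ} solved it by showing that all ultrafilters may be Tukey equivalent. The finer Rudin--Keisler order cannot collapse in this way. Kunen \cite{Ku} constructed two incomparable ultrafilters in $\mathsf{ZFC}$, and Shelah and Rudin \cite{SR} constructed $2^{\mathfrak c}$ of them. These constructions build all the ultrafilters at the same time, and so they leave open the following problem.

\begin{quote}
\emph{Is there, for every ultrafilter, another one that is Rudin--Keisler incomparable with it?}
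\end{quote}

This is the subject of Hindman's paper \cite{Hi}, and it appears in the problem lists of Hart and van Mill \cite{HvM1,HvM2}. The answer is positive if $\mathfrak u=\mathfrak c$. For an ultrafilter of character $\mathfrak c$ it is also positive if $\mathfrak c$ is singular \cite{Hi} or if $2^{<\mathfrak c}>\mathfrak c$ \cite{Bu}. Two classical models point in the other direction. In the model of Blass and Shelah \cite{BS} the order is downward directed, but it has no minimal elements. In a model of Shelah \cite[VI.5]{PIF} there is exactly one minimal element up to isomorphism, but this does not control the ultrafilters with no minimal element below them. As far as we know, no model with a negative answer was known. We obtain the strongest negative answer possible.

Throughout, $S=\{i<\omega_2:\operatorname{cf}(i)=\omega_1\}$.

\begin{thm}\label{main}
Assume $\mathsf{GCH}+\diamondsuit(S)$ and let $\U$ be a selective ultrafilter. There is a proper, $\omega^\omega$-bounding, $\aleph_2$-c.c.\ forcing in whose extension $\mathfrak c=\aleph_2$, the family $\U$ generates a selective ultrafilter, and this ultrafilter is Rudin--Keisler below every ultrafilter.
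\end{thm}

\begin{crl}\label{cor}
Each of the following statements is independent of $\mathsf{ZFC}$.
\begin{enumerate}
\item Some ultrafilter on $\omega$ is Rudin--Keisler comparable with all the others.
\item The Rudin--Keisler order on the class of non-principal ultrafilters on arbitrary sets has a least element.
\item The structure on $\omega$ with all relations and functions has a proper elementary extension that embeds elementarily into every proper elementary extension.
\end{enumerate}
\end{crl}

Here is the plan of the proof. We preserve $\U$ along an iteration of length $\omega_2$ and deal with each other ultrafilter in two moves, made at different stages. In the first move we take the trace $\W$ of that ultrafilter on the current model and add $\omega_1$ functions $f_\alpha$. If one of them sends the final ultrafilter to $\U$, we are done. Otherwise there are sets $A_\alpha\in\U$ such that the final ultrafilter contains the complement of every $f_\alpha^{-1}[A_\alpha]$. The sequence of these sets shows up at some later stage, and there we make the second move. We add a function $y$ that sends the complement of $f_\alpha^{-1}[A_\alpha]$, up to a $\W$-small set, into the $\alpha$-th member of $\U$. Then $y$ sends the final ultrafilter to $\U$.

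The second move is possible because the conditions of the first carry promises, which keep the set $\{\alpha:f_\alpha(k)\notin A_\alpha\}$ very small in a suitable sense. We do not claim that the second forcing is proper by itself, and we use no iteration theorem for it. Instead we fuse the entire iteration at once, so that the two moves share their partitions.

Several ingredients come from earlier work. Forcing with functions that are free on the pieces of a $\W$-partition is due to Shelah \cite{nwd}, and the version with uncountably many coordinates is from \cite{CZ}. Running several plays of a game along one chain of partitions is the idea behind the suitable filters of \cite{CZ}. Our amalgamation of conditions is that of Baumgartner and Laver \cite{BL}, and the use of tails of the iteration to preserve an ultrafilter follows \cite{BL,BS}. The promises, the second forcing and the joint fusion are the new parts.

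Section \ref{prelim} collects some standard facts. Sections \ref{frames} and \ref{forcings} introduce the iterands, and Section \ref{iteration} defines the iteration. Section \ref{fusion} contains the fusion, from which Section \ref{preservation} derives the preservation theorem. Section \ref{model} completes the proof, and the last section lists some questions.

\section{Preliminary remarks.}\label{prelim}

The following known observation explains why a least ultrafilter must have small character.

\begin{prp}\label{character}
If $\U$ has character $\mathfrak c$, then $\U\nleq_{RK}\W$ for some $\W$. If $\mathfrak u=\mathfrak c$, then $\W$ can be chosen incomparable with $\U$.
\end{prp}

\begin{proof}
List $\omega^\omega$ as $\{g_\alpha:\alpha<\mathfrak c\}$. Starting from the cofinite filter, build an increasing sequence of filters $\mathcal F_\alpha$ with at most $|\alpha|+\aleph_0$ generators. The filter $g_\alpha(\mathcal F_\alpha)$ has fewer than $\mathfrak c$ generators, so it omits some $A\in\U$. Add the complement of $g_\alpha^{-1}[A]$. If $\mathfrak u=\mathfrak c$, the resulting filter is not an ultrafilter, so we may also add a set that is not in $g_\alpha(\U)$. Let $\W$ extend all the $\mathcal F_\alpha$.
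\end{proof}

We use the following characterization of selectivity; see \cite[Section 4.5]{BJ}.

\begin{lemma}[Galvin, Shelah]\label{game}
Let $\U$ be selective. Suppose that in round $n$ Player I plays $A_n\in\U$ and Player II answers with $u_n\in A_n$. For every strategy of Player I there is a play following it in which $\{u_n:n\in\omega\}\in\U$.
\end{lemma}

In a countable support iteration $\langle\PP_\xi,\dot\QQ_\xi\rangle$, each $p(\xi)$ is a name forced by the weakest condition to belong to $\dot\QQ_\xi$. When we describe such a name only below some condition, it denotes the top element elsewhere. We write $G_\xi$ for the generic filter on $\PP_\xi$ and $G(\xi)$ for the one on $\QQ_\xi$.

\begin{lemma}\label{coordinatewise}
If $p\in\PP_\gamma$ and the value of $p(\xi)$ lies in $G(\xi)$ for all $\xi<\gamma$, then $p\in G_\gamma$.
\end{lemma}

\begin{proof}
Let $r$ force the hypothesis. Then $r\rs\xi$ forces that $r(\xi)$ and $p(\xi)$ are compatible. Choosing names for common extensions on the union of the two supports, we get a common extension of $r$ and $p$. The same applies to every extension of $r$, so $r$ forces $p\in\dot G_\gamma$.
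\end{proof}

From now on $V$ satisfies $\mathsf{GCH}+\diamondsuit(S)$, and $\U=\{Y_\alpha:\alpha<\omega_1\}$ is a selective ultrafilter in $V$. In forcing extensions $\U$ denotes this same family. A forcing \emph{preserves} $\U$ if every subset of $\omega$ in the extension contains a member of $\U$ or is disjoint from one. An ultrafilter $\W$ \emph{avoids} $\U$ if for every $g:\omega\to\omega$ there is $A\in\U$ with $g^{-1}[A]\notin\W$. An empty intersection of subsets of $\omega$ is $\omega$.

\section{Frames.}\label{frames}

In this section and the next we work in an extension of $V$ with the same $\omega_1$, and $\W$ is an ultrafilter there.

A \emph{cell} is a triple $e=(C_e,n_e,a_e)$ with $n_e\in\omega$, $\emptyset\neq C_e\subseteq\omega\setminus n_e$ and $a_e\in[\omega_1]^{<\omega}$. Let $\Pi$ be a partial function from $\omega_1$ to $\U$. A pair $(n,a)$ is \emph{$\Pi$-admissible} if $a\subseteq\dom\Pi$, the set $\bigcap_{\alpha\in a}Y_\alpha$ has an element $\leq n$, and $\min\Pi(\alpha)\leq n$ for all $\alpha\in a$. We say that $\Pi'$ \emph{refines} $\Pi$ if $\dom\Pi'\supseteq\dom\Pi$ and $\Pi'(\alpha)\subseteq\Pi(\alpha)$ for all $\alpha\in\dom\Pi$. It \emph{almost refines} $\Pi$ if finitely many exceptions are allowed in the last inclusion.

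\begin{dfn}
A \emph{frame} $\sigma$ consists of an ordinal $\delta_\sigma<\omega_1$, a function $\Pi_\sigma:\delta_\sigma\to\U$, and a set of cells with pairwise distinct numbers $n_e$, such that:
\begin{enumerate}
\item the sets $C_e$ are pairwise disjoint, none is in $\W$, and their union $\dom\sigma$ is in $\W$;
\item each pair $(n_e,a_e)$ is $\Pi_\sigma$-admissible;
\item each $\alpha<\delta_\sigma$ belongs to $a_e$ for all but finitely many cells $e$.
\end{enumerate}
A cell $e$ is \emph{built from} $\sigma$ if $C_e$ is a union of sets $C_d$, where each $d$ is a cell of $\sigma$ with $n_d\geq n_e$ and $a_d\supseteq a_e\cap\delta_\sigma$. These cells $d$ are the \emph{constituents} of $e$.

The forcing $\RR(\W)$ consists of all frames. We put $\tau\leq\sigma$ if $\Pi_\tau$ refines $\Pi_\sigma$ and every cell of $\tau$ is built from $\sigma$.
\end{dfn}

If $\tau\leq\sigma$, every cell built from $\tau$ is built from $\sigma$. In particular the order is transitive. Its top element has $\delta_\sigma=0$ and cells $(\{n\},n,\emptyset)$.

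A \emph{tail} of a frame is obtained by deleting finitely many cells. A frame is \emph{$(j,b)$-deep} if $n_e\geq j$ and $a_e\supseteq b$ for all its cells.

\begin{lemma}\label{framebasic}
Let $\sigma$ be a frame.
\begin{enumerate}
\item If $\tau\leq\sigma$ and $\sigma'$ is a tail of $\sigma$, then some tail of $\tau$ extends $\sigma'$. Hence generic filters are closed under tails.
\item If $\delta<\omega_1$ and $\Pi:\delta\to\U$ refines $\Pi_\sigma$, there is $\tau\leq\sigma$ with $\Pi_\tau=\Pi$.
\item For all $j\in\omega$ and $b\in[\omega_1]^{<\omega}$, the frame $\sigma$ has a $(j,b)$-deep extension.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), each deleted cell is a constituent of at most one cell of $\tau$. For (2), enumerate $\delta$ in order type at most $\omega$ and keep $C_e$ and $n_e$. Replace $a_e$ by the longest initial segment $a$ of the enumeration such that $|a|\leq n_e$, the pair $(n_e,a)$ is $\Pi$-admissible, and $a\cap\delta_\sigma\subseteq a_e$. For (3), use (2) to get $b\subseteq\delta_\tau$ and then pass to a tail.
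\end{proof}

\begin{lemma}\label{limitframe}
Let $\delta<\omega_1$ and $\Pi:\delta\to\U$. Let $\langle b_j:j\geq j_0\rangle$ be an increasing sequence of finite sets with union $\delta$, such that each $(j,b_j)$ is $\Pi$-admissible. Let $\langle\sigma_j:j\geq j_0\rangle$ be a decreasing sequence of frames such that $\sigma_j$ is $(j,b_j)$-deep, $\Pi$ almost refines $\Pi_{\sigma_j}$, and
\[C_j=\dom\sigma_j\setminus\dom\sigma_{j+1}\neq\emptyset.\]
Then the sets $C_j$ partition $\dom\sigma_{j_0}$. Suppose $\bigcup_{j\in J}C_j\in\W$. Then $\delta$, $\Pi$ and the cells $e_j=(C_j,j,b_j)$, $j\in J$, form a frame $\sigma_\infty$, which forces every $\sigma_j$ into the generic filter.
\end{lemma}

\begin{proof}
Since $\dom\sigma_j\subseteq\omega\setminus j$, the $C_j$ partition $\dom\sigma_{j_0}$. None of them is in $\W$, so $J$ is infinite and $\sigma_\infty$ is a frame. For $l\geq j$ the cell $e_l$ is built from $\sigma_l$, hence from $\sigma_j$. Given $\tau\leq\sigma_\infty$, delete the finitely many cells that have a constituent $e_l$ with $l<j$. Then use Lemma \ref{framebasic}(2) to shrink $\Pi_\tau$ at finitely many places so that it refines $\Pi_{\sigma_j}$. The result extends both $\tau$ and $\sigma_j$.
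\end{proof}

\begin{crl}\label{closed}
For every decreasing $\omega$-sequence in $\RR(\W)$, some frame forces all its terms into the generic filter. So $\RR(\W)$ is proper and adds no $\omega$-sequences of ordinals.
\end{crl}

\begin{proof}
Given $\langle\sigma_j:j\in\omega\rangle$, let $\delta=\sup_j\delta_{\sigma_j}$ and enumerate it as $\{\alpha_m\}$. Let $\Pi(\alpha_m)$ be the intersection of those $\Pi_{\sigma_j}(\alpha_m)$, $j\leq m$, that are defined. Choose slowly growing sets $b_j\subseteq\delta_{\sigma_j}$. Replace the $\sigma_j$ successively by suitable tails, and apply Lemma \ref{limitframe} with $J=\omega$.
\end{proof}

\section{The two moves.}\label{forcings}

Let $H$ be generic for $\RR(\W)$. Let $X$ be the compact space $\{x\in\omega^\omega:\forall k\ x(k)\leq k\}$. Closed sets are identified with their codes and are reinterpreted in larger models.

An \emph{option} for a cell $e$ is a function $o:a_e\to\{0,\dots,n_e\}$. A point $x=\langle x_\alpha:\alpha<\omega_1\rangle$ of $X^{\omega_1}$ \emph{follows} $o$ on $e$ if, for each $\alpha\in a_e$, the function $x_\alpha$ has constant value $o(\alpha)$ on $C_e$. If $e$ is built from $\sigma$, then $x$ \emph{obeys $\sigma$ on $e$} if
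\[x_\alpha[C_d]\subseteq\Pi_\sigma(\alpha)\quad\text{for every constituent $d$ of $e$ and every }\alpha\in a_d\setminus a_e.\]
So $\Pi_\sigma$ is a promise about the coordinates that stop being free when cells are merged. Following and obeying are closed conditions on $x$.

\begin{dfn}
The forcing $\QQ(H)$ consists of the pairs $c=(\sigma_c,K_c)$ such that:
\begin{enumerate}
\item $\sigma_c\in H$;
\item $K_c\subseteq X^{\omega_1}$ is closed and depends only on the coordinates below $\delta_{\sigma_c}$;
\item every choice of options for the cells of $\sigma_c$ is followed by some $x\in K_c$.
\end{enumerate}
We put $(\tau,L)\leq(\sigma,K)$ if $\tau\leq\sigma$, $L\subseteq K$, and every $x\in L$ obeys $\sigma$ on every cell of $\tau$.
\end{dfn}

\begin{lemma}\label{Qbasic}
Let $(\sigma,K)\in\QQ(H)$.
\begin{enumerate}
\item Suppose $(\tau,L)\leq(\sigma,K)$, the cell $e$ is built from $\tau$, and $x\in L$ obeys $\tau$ on $e$. Then $x$ obeys $\sigma$ on $e$. In particular the order is transitive.
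\item Let $\mathcal E$ be a family of cells built from $\sigma$, with pairwise disjoint sets $C_e$. Every choice of options for $\mathcal E$ is followed by some $x\in K$ that obeys $\sigma$ on all members of $\mathcal E$.
\item If $\tau\leq\sigma$ is in $H$, then $(\sigma,K)$ has an extension with frame $\tau$.
\item If $X^{\omega_1}$ is covered by finitely many clopen sets, then $(\sigma,K)$ has an extension whose closed set is contained in one of them.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $d$ be a $\sigma$-constituent of $e$. It is a constituent of some $\tau$-constituent $d'$ of $e$. Let $\alpha\in a_d\setminus a_e$. If $\alpha\notin a_{d'}$, use that $x$ obeys $\sigma$ on $d'$. Otherwise $x_\alpha[C_{d'}]\subseteq\Pi_\tau(\alpha)\subseteq\Pi_\sigma(\alpha)$.

(2) Let $o$ be the option chosen for $e\in\mathcal E$ and let $d$ be a constituent of $e$. For $d$ choose the option that agrees with $o$ on $a_d\cap a_e$ and has value $\min\Pi_\sigma(\alpha)$ at each $\alpha\in a_d\setminus a_e$. These values are at most $n_d$. Choose any options for the remaining cells of $\sigma$, and take $x\in K$ following all of them. The coordinates $\alpha\geq\delta_\sigma$ can then be changed as required.

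(3) By (2), we may take the set of those $x\in K$ that obey $\sigma$ on all cells of $\tau$.

(4) By (3) we may assume that the clopen sets depend only on coordinates below $\delta_\sigma$. For each of them, say $O$, the choices of options followed by a point of $K\cap O$ form a closed subset of the product of the finite sets of options. One of these closed sets has an interior point. For that $O$ and some tail $\sigma'$ of $\sigma$, the pair $(\sigma',K\cap O)$ is an extension.
\end{proof}

Let $G$ be generic for $\QQ(H)$. By (4), the sets $K_c$, $c\in G$, meet in a single point $f=\langle f_\alpha:\alpha<\omega_1\rangle$. By compactness every neighbourhood of $f$ contains some $K_c$ with $c\in G$. Each $\tau\in H$ is extended by the frame of some member of $G$, by (3). If $(\sigma,K)\in G$ and $\sigma'$ is a tail of $\sigma$, then $(\sigma',K)\in G$, by Lemma \ref{framebasic}(1).

Now pass to any further extension containing a sequence $\vec A=\langle A_\alpha:\alpha<\omega_1\rangle$ of members of $\U$. For a cell $e$ and $\varepsilon\leq\omega_1$ let
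\[Z_\varepsilon(e)=\{m\leq n_e: m\in Y_\alpha\text{ for every }\alpha\in a_e\cap\varepsilon\text{ such that }f_\alpha[C_e]\nsubseteq A_\alpha\}.\]
If $e$ is a cell of a frame, this set is nonempty by admissibility.

\begin{dfn}
Let $K\subseteq X$ be closed. A pair $(c,\varepsilon)$ \emph{certifies} $K$ if $c\in G$, the function $\Pi_{\sigma_c}$ refines $\vec A\rs\varepsilon$, and the following holds: for every choice of numbers $m_e\in Z_\varepsilon(e)$, where $e$ ranges over the cells of $\sigma_c$, some $y\in K$ has constant value $m_e$ on each $C_e$.

The forcing $\DD(\vec A)$ consists of the certified closed sets, ordered by inclusion.
\end{dfn}

The whole space $X$ is certified with $\varepsilon=0$. The argument for Lemma \ref{Qbasic}(4) applies again. So the generic filter of $\DD(\vec A)$ determines a point $y\in X$, each of whose neighbourhoods contains a member of the filter.

The next lemma is the reason for the promises.

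\begin{lemma}\label{Z}
Suppose $e$ is built from $\sigma$ and $f$ obeys $\sigma$ on $e$. Let $\varepsilon\leq\delta_\sigma$ and $\varepsilon\leq\varepsilon'\leq\omega_1$, and assume $\Pi_\sigma(\alpha)\subseteq A_\alpha$ for all $\alpha\in\varepsilon\setminus a_e$. Then $Z_{\varepsilon'}(e)\subseteq Z_\varepsilon(d)$ for every constituent $d$ of $e$.

Consequently, if $(c,\varepsilon)$ certifies $K$, $c'\leq c$ is in $G$, $\varepsilon'\geq\varepsilon$, and $\Pi_{\sigma_{c'}}$ refines $\vec A\rs\varepsilon'$, then $(c',\varepsilon')$ certifies $K$.
\end{lemma}

\begin{proof}
Let $m\in Z_{\varepsilon'}(e)$, so that $m\leq n_e\leq n_d$. Suppose $\alpha\in a_d\cap\varepsilon$ and $f_\alpha[C_d]\nsubseteq A_\alpha$. If $\alpha\notin a_e$, obedience would give $f_\alpha[C_d]\subseteq\Pi_\sigma(\alpha)\subseteq A_\alpha$. Hence $\alpha\in a_e$, and so $m\in Y_\alpha$. For the second statement, note that $f\in K_{c'}$ obeys $\sigma_c$ on each cell of $\sigma_{c'}$. Give each constituent the number chosen for the cell containing it.
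\end{proof}

\begin{lemma}\label{purpose}
Assume that each proper initial segment of $\vec A$ is refined by a function in $V$ with countable domain. Then $\DD(\vec A)$ forces that for every $\alpha<\omega_1$ there is $B\in\W$ such that
\[y\big[B\setminus f_\alpha^{-1}[A_\alpha]\big]\subseteq Y_\alpha.\]
\end{lemma}

\begin{proof}
Let $K$ be a condition. By the assumption, Lemma \ref{framebasic}(2), genericity and Lemma \ref{Z}, it has a certificate $(c,\varepsilon)$ with $\varepsilon>\alpha$. Passing to a tail, we may assume that $\alpha\in a_e$ for all cells $e$ of $\sigma_c$. Let $K'$ consist of the members of $K$ that map each of these sets $C_e$ into $Z_\varepsilon(e)$.Then $K'$ has the same certificate, and it forces the conclusion with $B=\dom\sigma_c$. Indeed, if $k\in C_e$ and $f_\alpha(k)\notin A_\alpha$, then $Z_\varepsilon(e)\subseteq Y_\alpha$.
\end{proof}

\section{The iteration.}\label{iteration}

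We define a countable support iteration $\langle\PP_\xi,\dot\QQ_\xi:\xi<\omega_2\rangle$. The members of $S$ are called \emph{bases}. Each base $i$ contributes three nontrivial stages, and all other stages are trivial.

\begin{itemize}
\item $\QQ_i=\RR(\W_i)$. Here $\W_i$ is the value of the $\PP_i$-name given by the $\diamondsuit(S)$-sequence, if that value is an ultrafilter avoiding $\U$. Otherwise it is some other ultrafilter avoiding $\U$.
\item $\QQ_{i+1}=\QQ(G(i))$. We say that the stage $i+1$ has base $i$.
\item $\QQ_{i+2}=\DD(\vec A)$, formed with respect to $G(i'+1)$. The base $i'\leq i$ and the $\PP_{i+2}$-name for $\vec A\in\U^{\omega_1}$ are supplied by bookkeeping in $V$. We call $i+2$ a \emph{$\DD$-stage} with base $i'$.
\end{itemize}
The bookkeeping ensures that every pair consisting of a base and a $\PP_\xi$-name, $\xi<\omega_2$, for a member of $\U^{\omega_1}$ is used at some stage.

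\begin{thm}\label{pres}
For every $\gamma\leq\omega_2$:
\begin{enumerate}
\item $\PP_\gamma$ is proper. For every name $\dot g$ for a function from $\omega$ to $V$, densely many conditions force $\forall n\ \dot g(n)\in M_n$ for some sequence $\langle M_n\rangle\in V$ of finite sets.
\item If $\gamma<\omega_2$, the Boolean completion of $\PP_\gamma$ has a dense subset of size at most $\aleph_1$.
\item $\PP_\gamma$ preserves $\U$.
\end{enumerate}
\end{thm}

The theorem is proved by induction, together with the definition of the iteration. By (1) and (2), $\mathsf{CH}$ holds in $V[G_i]$ for $i<\omega_2$, and there are only $\aleph_2$ names to keep track of. By $\mathsf{CH}$ there is a selective ultrafilter in $V[G_i]$ that is not isomorphic to the one generated by $\U$. It avoids $\U$, so $\W_i$ can always be chosen.

If $\gamma-1$ is a base, the theorem for $\gamma$ follows from the theorem for $\gamma-1$, by $\mathsf{CH}$ and Corollary \ref{closed}. If $\gamma-1$ is a trivial stage there is nothing to prove. The other cases occupy the next two sections.

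A finite set $F$ of nontrivial stages is \emph{closed} if it contains the base of each of its members, and contains $i+1$ whenever it contains a base $i$.

\begin{dfn}
Let $i$ be a base. A condition $p$ is \emph{tidy at $i+1$} if $p\rs(i+1)$ forces that $p(i)$ extends the frame of $p(i+1)$. It is \emph{tidy at a $\DD$-stage $\beta$} with base $i$ if $p\rs\beta$ forces that $p(\beta)$ has a certificate of the form $(p(i+1),\varepsilon)$. It is \emph{$F$-tidy} if it is tidy at all members of $F$ that are not bases.
\end{dfn}

\begin{lemma}\label{tidy}
If $p$ is tidy at $\beta$, $r\leq p$ and $r(\beta)=p(\beta)$, then $r$ is tidy at $\beta$. Any condition can be made tidy at $\beta$ by strengthening only its restriction to $\beta$. Hence the $F$-tidy conditions are dense.
\end{lemma}

\begin{proof}
The first statement follows from transitivity and Lemma \ref{Z}.

For the second, let $\beta$ be a $\DD$-stage with base $i$, and take a generic $G_\beta$ containing $p\rs\beta$. The value of $p(\beta)$ has a certificate $(c,\varepsilon)$, and $c$ is the value of $r(i+1)$ for some $r\in G_\beta$. Take $r'\in G_\beta$ below $r$ and $p\rs\beta$ that forces this. By Lemma \ref{Z}, $r'$ forces that $(r'(i+1),\varepsilon)$ is a certificate too. The stages $i+1$ are handled in the same way.

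For the last statement, go through $F$ from the top down.
\end{proof}

\section{Fusing the whole iteration.}\label{fusion}

Assume Theorem \ref{pres} below $\gamma$, where $\gamma$ is a limit ordinal or $\gamma-1$ is a nontrivial stage other than a base. Fix $p\in\PP_\gamma$.

The construction has two modes. Mode A will give clauses (1) and (2). In Mode B, which will give clause (3), we are also handed a name $\dot x$ for a subset of $\omega$ such that
\begin{equation}\label{positive}
\text{no extension of $p$ forces that $\dot x$ is disjoint from a member of $\U$.}
\end{equation}

\subsection{Preparations}
Let $N\prec H(\theta)$ be countable and contain all these objects. Let $\delta=N\cap\omega_1$. Fix the following lists:
\begin{itemize}
\item $\langle\alpha_n\rangle$ enumerates $\delta$ without repetitions;
\item $\langle D_n\rangle$ enumerates the dense open subsets of $\PP_\gamma$ in $N$;
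\item $\langle\dot\Pi_n\rangle$ enumerates the $\PP_\gamma$-names in $N$ for partial functions from $\omega_1$ to $\U$;
\item $\langle F_n\rangle$ is an increasing sequence of closed sets whose union is the set of nontrivial stages in $N\cap\gamma$.
\end{itemize}

In Mode B we also fix ordinals $\gamma_n\in N\cap\gamma$. If $\gamma$ is a limit, $\gamma_n$ lies above all members of $F_n$. If $\gamma$ is a successor, we put $\gamma_n=\gamma-1$, require $\gamma-1\in F_0$, and call the base of $\gamma-1$ \emph{special}. In all other cases there is no special base.

Say that $r\leq p$ is \emph{$n$-ready with witness $A\in\U$} if for each $u\in A$ there is $r^+\leq r$ such that $r^+\rs\gamma_n=r\rs\gamma_n$ and $r^+\Vdash u\in\dot x$. This property survives any strengthening of $r\rs\gamma_n$.

\begin{lemma}\label{ready}
In Mode B, every $r\leq p$ can be made $n$-ready by strengthening only $r\rs\gamma_n$.
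\end{lemma}

\begin{proof}
Write $\xi=\gamma_n$. Let $\dot z$ be the $\PP_\xi$-name for the set of $u$ such that some $r'\leq r$ with $r'\rs\xi\in G_\xi$ forces $u\in\dot x$. Suppose an extension of $r\rs\xi$ forces $\dot z\cap A=\emptyset$, where $A\in\U$. Appending $r\rs[\xi,\gamma)$ to it gives a condition that forces $\dot x\cap A=\emptyset$, contrary to \eqref{positive}. As $\PP_\xi$ preserves $\U$, we can therefore strengthen $r\rs\xi$ so that it forces $A\subseteq\dot z$ for some $A\in\U$.

For $u\in A$ choose a $\PP_\xi$-name $\dot r_u$ for a witness $r'$. As $\PP_\xi$ is proper, we may assume that all the $\dot r_u$ are forced to lie in one countable set from $V$. For $\eta\geq\xi$ let $r^+(\eta)$ be the name that equals $r'(\eta)$ when $\dot r_u=r'$. This defines a condition $r^+\leq r$ with countable support. It forces $\dot r_u\in\dot G_\gamma$ by Lemma \ref{coordinatewise}, so it forces $u\in\dot x$.
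\end{proof}

\subsection{Histories}
At every moment we shall have a current set $F=F_n$, a finite set of \emph{histories} $t$, and conditions $p_t\in N$ below $p$. A history assigns to each member of $F$ a \emph{label}, which is a finite record of choices. We keep the following invariant:
\begin{equation}\label{causal}
\text{for every $\xi\leq\gamma$, the condition $p_t\rs\xi$ depends only on $t\rs\xi$.}
\end{equation}
As time goes on, labels get longer and histories split. The condition of a history is always below those of its predecessors.

Given $t$ and $r\leq p_t$ in $N$, to \emph{insert $r$ at $t$} is to do the following. Replace $p_t$ by $r$. For $t'\neq t$, let $\beta$ be the least stage at which $t'$ and $t$ differ, and replace $p_{t'}$ by $r\rs\beta{}^\frown p_{t'}\rs[\beta,\gamma)$. This strengthens all the conditions and keeps \eqref{causal}. By Lemma \ref{tidy}, if $r$ and $p_{t'}$ are tidy at some stage, so is the new $p_{t'}$.

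Labels at bases are empty. The label at $i+1$, for a base $i$, starts with a \emph{bit}. If $i$ is special, this label also records, for each round, whether the round is \emph{marked}. In Mode B with $\gamma$ a limit, every history is regarded as marking every round. Further entries of the labels are described below.

\subsection{Rounds and steps}
The construction runs in rounds $n\in\omega$. Each round consists of finitely many steps, and the steps are numbered consecutively by $j\in\omega$. Along the way we define a function $\Pi:\delta\to\U$ and finite sets $b_j\subseteq\delta$, with $b_0=\emptyset$. We begin with a single history and an $F_0$-tidy extension of $p$ in $N$.

At the beginning of round $n$ all conditions are $F_n$-tidy. Let $j$ be the number of the next step. We add the new members of $F_n$ to the histories. For each new base $i$ we split the histories according to the two values of its bit, and we strengthen $p_t(i)$ to a name for a $(j,b_j)$-deep frame, chosen depending only on $t\rs i$. If there is a special base, we split each history into one that marks round $n$ and one that does not.

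The round has two \emph{passes}. Each pass has one step for every function $s:F_n\cap S\to2$, and we write $s_j$ for the function belonging to step $j$.

A history $t$ is \emph{active} at step $j$ if its bits agree with $s_j$. A base $i\in F_n$ is \emph{open} for $t$ at step $j$ if the bit of $t$ for $i$ equals $s_j(i)$, or if $i$ is special and $t$ marks the round. Otherwise $i$ is \emph{protected} for $t$. Thus each history is active once in each pass, and then all bases are open for it.

Step $j$ has two parts. Let $p_t^j$ be the condition of $t$ at the beginning of the step.

\medskip
\noindent\emph{Part (a).} Take the active histories $t$ one at a time. Choose an $F_{n+1}$-tidy $r\leq p_t$ in $N\cap D_n$ that decides, for each $l\leq n$, whether $\dot\Pi_l(\alpha_n)$ is defined and what its value is. Insert $r$ at $t$.

In the first pass of Mode B, we also require $r$ to be $n$-ready. For this we apply Lemma \ref{ready} and then restore tidiness below $\gamma_n$ by Lemma \ref{tidy}.

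If $i$ is protected for $t$, then $t$ differs at $i+1$ from every active history. So Part (a) does not change $p_t(\beta)$ for any $\beta\geq i+1$.

\medskip
\noindent\emph{Part (b).} Let $b_{j+1}=\{\alpha_m:m<l\}$, where $l\leq n$ is largest such that $(j+1,b_{j+1})$ is $\Pi$-admissible. The values $\Pi(\alpha_m)$, $m<n$, have been defined in earlier rounds.

For each base $i$ that is protected for $t$, we extend $t$ in all possible ways as follows. We append a function $o:b_j\to j+1$ to the label at $i+1$, and a number $m\leq j$ to the label at each $\DD$-stage in $F_n$ with base $i$. The condition of such an extension of $t$ is obtained from $p_t$ by the following changes at the stages in $F_n$.

\begin{enumerate}
\item[(b1)] \emph{At every base $i$, open or protected.} Write $\sigma_j$ for $p^j_t(i)$. Replace the present $p_t(i)$ by a name $\sigma_{j+1}$ for a $(j+1,b_{j+1})$-deep extension of it whose domain is a proper subset of $\dom\sigma_j$. The name is chosen depending only on $t\rs i$. Put
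\[C_j=\dom\sigma_j\setminus\dom\sigma_{j+1},\qquad e_j=(C_j,j,b_j).\]
Since $\sigma_j$ is $(j,b_j)$-deep, the cell $e_j$ is built from $\sigma_j$.

\item[(b2)] \emph{At $i+1$, if $i$ is protected.} Let $p_t(i+1)=(\rho,K)$. Replace it by $(\sigma_{j+1},K')$, where $K'$ consists of the $x\in K$ that follow $o$ on $e_j$ and obey $\rho$ on $e_j$ and on all cells of $\sigma_{j+1}$.

\item[(b3)] \emph{At a $\DD$-stage $\beta$ whose base is protected.} Let $p_t(\beta)=K$. If $m\in Z_{\omega_1}(e_j)$, replace it by the set of $y\in K$ with constant value $m$ on $C_j$. Otherwise leave it alone.
\end{enumerate}
All of this describes names, which can be chosen in $N$, and it keeps \eqref{causal}.

We check that (b2) and (b3) produce conditions. We use that $p^j_t$ is tidy at the stages in question, which is verified below. In (b2), tidiness gives $\sigma_j\leq\rho$. So $e_j$ and the cells of $\sigma_{j+1}$ are built from $\rho$, and their sets are disjoint. By Lemma \ref{Qbasic}(2), $(\sigma_{j+1},K')$ is an extension of $(\rho,K)$.

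In (b3), the set $K$ is certified by $(p_t(i+1),\varepsilon)$ for some $\varepsilon$. The new condition at $i+1$ forces that $f$ obeys $\rho$ on $e_j$ and on all cells of $\sigma_{j+1}$. By Lemma \ref{Z}, the value $m$ on $C_j$ and any choice of values from the sets $Z_\varepsilon(e)$ on the cells $e$ of $\sigma_{j+1}$ are realized together by a member of $K$. So the new set is certified by the new condition at $i+1$ and the same $\varepsilon$. In particular, Part (b) preserves tidiness.

\medskip
\noindent\emph{Between the passes, in Mode B.} Every history $t$ that marks round $n$ is now $n$-ready, with some witness $A_t$. Indeed, it was $n$-ready after its active step in the first pass. Since then only its restriction to $\gamma_n$ has changed. For limit $\gamma$ this is because $F_n\subseteq\gamma_n$, and for successor $\gamma$ it is because the special base is open throughout a marked round.

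Choose a number $u_n$ in the intersection of these finitely many sets $A_t$. For each $t$ that marks the round, replace $p_t$ by an extension in $N$ that has the same restriction to $\gamma_n$ and forces $u_n\in\dot x$.

\medskip
\noindent\emph{The end of the round.} Let $\Pi(\alpha_n)$ be the intersection of all the values of $\dot\Pi_l(\alpha_n)$, $l\leq n$, that are decided by the finitely many current conditions $p_t$. Then $\Pi(\alpha_n)\in\U$.

\medskip
It remains to verify tidiness. The only operation that can destroy tidiness at a member of $F_n$ is the one between the passes. It can do so only at $\gamma-1$, and only for a history that marks the round. The base of $\gamma-1$ is open for that history during the whole round, so (b2) and (b3) are not applied there. After its active step in the second pass, every history has an $F_{n+1}$-tidy condition, and this persists to the end of the round. So the construction can be carried out.

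The sets $b_j$ increase and exhaust $\delta$. In Mode B the construction is a strategy for Player I in the game of Lemma \ref{game}, so we may assume that
\[\{u_n:n\in\omega\}\in\U.\]

\subsection{The limit condition}

\begin{prp}\label{limit}
There are a condition $q\in\PP_\gamma$ and a name for a sequence $\langle t_j:j\in\omega\rangle$, where $t_j$ is a history at the beginning of step $j$ and $t_{j+1}$ extends $t_j$, such that $q$ forces $p^j_{t_j}\in\dot G_\gamma$ for all $j$. In Mode B, $q$ also forces that $\{u_n:\text{the $t_j$ mark round }n\}$ is in $\U$.
\end{prp}

\begin{proof}
The support of $q$ is $\bigcup_nF_n$. By recursion on $\beta$ we define $q(\beta)$ and a $\PP_{\beta+1}$-name for the \emph{actual} labels at $\beta$. We maintain that $q\rs\beta$ forces:
\begin{equation}\label{IH}
p^j_t\rs\beta\in G_\beta\text{ for all $j$ and all histories $t$ whose labels below $\beta$ are the actual ones.}
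\end{equation}
Lemma \ref{coordinatewise} takes care of limit ordinals $\beta$. Stages outside the support are trivial in all the conditions $p^j_t$.

Let $\beta$ be in the support, and work in $V[G_\beta]$, where $q\rs\beta\in G_\beta$. By \eqref{IH} and the choice of the sets $D_n$, the filter $G_\beta$ is generic over $N$. By the definition of $\Pi$ we also have:
\begin{equation}\label{refine}
\parbox{0.85\textwidth}{if $\Pi'$ is the value of a $\PP_\beta$-name in $N$ for a function from an ordinal $\leq\omega_1$ to $\U$, then $\Pi$ almost refines $\Pi'\rs\delta$.}
\end{equation}

\medskip
\noindent\emph{Case 1: $\beta=i$ is a base.} Let $j_0$ be the first step at which $i$ is present. The actual labels below $i$ determine the frames $\sigma_j$ and the cells $e_j$ of (b1), for all $j\geq j_0$. The whole sequence lies in $V[G_i]$, and it does not depend on the labels at $i+1$ or above. We have $\delta_{\sigma_j}<\delta$, and $\Pi$ almost refines $\Pi_{\sigma_j}$ by \eqref{refine}.

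We now choose the actual bit and marks, which belong to the label at $i+1$. The two sets $\bigcup\{C_j:s_j(i)=b\}$, $b<2$, are disjoint. Let the bit be the least $b$ for which this set is not in $\W_i$.

If $i$ is special, define $g(k)=u_n$ when $k\in C_j$ and step $j$ belongs to round $n$, and $g(k)=0$ elsewhere. Since $\W_i$ avoids $\U$, there is $A\in\U$ with $g^{-1}[A]\notin\W_i$. Mark exactly the rounds $n$ with $u_n\in A$. The numbers $u_n$ of the marked rounds form the set $A\cap\{u_n:n\in\omega\}$, which is in $\U$.

Let $J$ be the set of steps at which $i$ is protected under these choices. The union of the $C_j$ with $j\notin J$ is not in $\W_i$, so $\bigcup_{j\in J}C_j\in\W_i$. Let $q(i)$ be the frame $\sigma_\infty$ of Lemma \ref{limitframe}. It forces all the $\sigma_j$ into $G(i)$, as required.

\medskip
\noindent\emph{Case 2: $\beta=i+1$ for a base $i$.} The bit and the marks have been chosen. A sequence $\ell=\langle o_j:j\in J\rangle$ of options for the cells $e_j$ therefore determines the labels at $\beta$. It gives a decreasing sequence of conditions
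\[c^j_\ell=(\rho^j_\ell,K^j_\ell)\in\QQ(G(i)),\]
the values of $p^j_t(\beta)$, and $c^j_\ell$ depends only on $\ell\rs j$. Put
\[K_\infty=\bigcap_j\bigcup_\ell K^j_\ell .\]
Each union is finite, so $K_\infty$ is closed, and it depends only on coordinates below $\delta$. By (b2), the members of $K^{j+1}_\ell$ follow $o_j$ on $e_j$ when $j\in J$. Hence each $x\in K_\infty$ follows exactly one sequence $\ell$, and it lies in $K^j_\ell$ for all $j$. By compactness every $\ell$ is followed by some $x\in K_\infty$. So $c_\infty=(\sigma_\infty,K_\infty)$ is a condition, and we let $q(\beta)=c_\infty$. The actual labels at $\beta$ are given by the sequence $\ell$ that the generic point $f$ follows.

Suppose $c_\infty\in G(\beta)$. We must show that $c^j_\ell\in G(\beta)$ for this $\ell$, and it is enough to consider $j\in J$. Write $\rho=\rho^j_\ell$. By tidiness $\sigma_j\leq\rho$. By \eqref{refine}, the set $b$ of those $\alpha<\delta_\rho$ with $\Pi(\alpha)\nsubseteq\Pi_\rho(\alpha)$ is finite.

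Following $\ell\rs j$ is a clopen condition satisfied by $f$. So there is $(\tau,L)\leq c_\infty$ in $G(\beta)$ all of whose points follow $\ell\rs j$, and then $L\subseteq K^j_\ell$. We may assume that $\tau\leq\sigma_j$ and that $a_e\supseteq b$ for all cells $e$ of $\tau$. We claim that $(\tau,L)\leq c^j_\ell$. Only obedience remains to be checked.

Let $x\in L$, let $e$ be a cell of $\tau$, let $d$ be a $\rho$-constituent of $e$, and let $\alpha\in a_d\setminus a_e$. The set $C_e$ is a union of sets $C_l$ with $l\in J$ and $l\geq j$, and each such $e_l$ is built from $\rho$. So $d$ is a constituent of one such $e_l$. There are two possibilities.
\begin{itemize}
\item If $\alpha\in b_l$, we use that $x$ obeys $\sigma_\infty$ on $e$. This gives $x_\alpha[C_l]\subseteq\Pi(\alpha)$, and $\Pi(\alpha)\subseteq\Pi_\rho(\alpha)$ because $\alpha\notin b$.
\item If $\alpha\notin b_l$, let $\ell'$ be the sequence that $x$ follows. Then $x\in K^{l+1}_{\ell'}$, so by (b2) the point $x$ obeys $\rho^l_{\ell'}$ on $e_l$. Since $\ell'\rs j=\ell\rs j$, we have $c^l_{\ell'}\leq c^j_\ell$. By Lemma \ref{Qbasic}(1), $x$ obeys $\rho$ on $e_l$.
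\end{itemize}
In both cases $x_\alpha[C_d]\subseteq\Pi_\rho(\alpha)$, which proves the claim.

\medskip
\noindent\emph{Case 3: $\beta$ is a $\DD$-stage with base $i$ and sequence $\vec A$.} Let $J$, $\sigma_\infty$ and $c_\infty$ be the objects defined above for $i$, so that $c_\infty\in G(i+1)$. Let $J'$ consist of the steps in $J$ at which $\beta$ is present.

Consider the sequences $\ell=\langle m_j:j\in J'\rangle$ with $m_j\in Z_{\omega_1}(e_j)=Z_\delta(e_j)$. Each of them determines the labels at $\beta$, and hence a decreasing sequence of conditions $K^j_\ell\in\DD(\vec A)$. Let $K_\infty=\bigcap_j\bigcup_\ell K^j_\ell$. By (b3), exactly as in Case 2, each $y\in K_\infty$ takes constant values on the sets $C_j$, $j\in J'$. These values form one of the sequences $\ell$, the point $y$ lies in all the $K^j_\ell$, and every $\ell$ occurs.

We show that $K_\infty$ is certified. By \eqref{refine}, the set $b$ of those $\alpha<\delta$ with $\Pi(\alpha)\nsubseteq A_\alpha$ is finite. By Lemma \ref{framebasic} and genericity there is $c\leq c_\infty$ in $G(i+1)$ with three properties:
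\begin{itemize}
\item $\Pi_{\sigma_c}$ refines $\vec A\rs\delta$;
\item each cell $e$ of $\sigma_c$ has $a_e\supseteq b$;
\item all $\sigma_\infty$-constituents of these cells are of the form $e_j$ with $j\in J'$.
\end{itemize}
The point $f$ obeys $\sigma_\infty$ on each such $e$. So Lemma \ref{Z} gives $Z_\delta(e)\subseteq Z_\delta(e_j)$ for each constituent $e_j$ of $e$. Therefore $(c,\delta)$ certifies $K_\infty$.

Let $q(\beta)=K_\infty$, and let the actual labels be given by the sequence $\ell$ of values of the generic point $y$. For each $j$, some member of $G(\beta)$ below $K_\infty$ consists of points that take the values $\ell\rs j$. It is contained in $K^j_\ell$, and so $K^j_\ell\in G(\beta)$.

\medskip
This completes the recursion. The histories $t_j$ are formed from the actual labels. The last statement of the proposition was checked in Case 1 when there is a special base. When $\gamma$ is a limit, all rounds are marked and it holds by the choice of the $u_n$.
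\end{proof}

\section{Proof of the preservation theorem.}\label{preservation}

We finish the inductive step of Theorem \ref{pres}.

\medskip
\noindent\emph{Clause (1).} Use Mode A. The condition $q$ forces $p\in\dot G_\gamma$. For each $n$ it also forces that one of the finitely many conditions present at the end of round $n$ is in $\dot G_\gamma$, and all of these belong to $D_n\cap N$. So a common extension of $q$ and $p$ is $N$-generic, and it confines every name in $N$ for an element of $V$ to a finite set.

\medskip
\noindent\emph{Clause (2).} Let $\gamma<\omega_2$. Say that two runs of Mode A, over models $N$ and $N'$, have the same \emph{type} if the following hold:
\begin{itemize}
\item $N\cap\gamma=N'\cap\gamma$;
\item the runs have the same $F_n$, $s_j$, $b_j$, $\Pi$ and histories;
\item some isomorphism $\pi:N\to N'$ fixes $\gamma$ and the iteration, and maps each $p^j_t$ to its counterpart in the second run.
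\end{itemize}
By $\mathsf{CH}$ there are at most $\aleph_1$ types.

Let $q$ and $q'$ come from runs of the same type. We show by induction on $\beta$ that $q\rs\beta$ and $q'\rs\beta$ lie in the same generic filters and give the same actual labels. Limit ordinals are covered by Lemma \ref{coordinatewise}. Suppose the statement holds at $\beta\in N\cap\gamma$ and $q\rs\beta\in G_\beta$.

The filter $G_\beta\cap N$ is generated by the conditions $p^j_t\rs\beta$ in \eqref{IH}, and likewise for $N'$. So $\pi$ extends to an isomorphism from $N[G_\beta]$ onto $N'[G_\beta]$, which fixes all hereditarily countable sets. The conditions of $\QQ_\beta$ are coded by hereditarily countable sets. Hence $p^j_t(\beta)$ and $\pi(p^j_t)(\beta)$ have the same value. In Mode A the value of $q(\beta)$ and the actual labels at $\beta$ are computed canonically from these values and from data common to both runs. This completes the induction.

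Every $p$ is forced into the generic filter by some $q$. So one condition $q$ of each type gives a dense subset of the completion.

\medskip
\noindent\emph{Clause (3).} Let $p$ be a condition and $\dot x$ a name for a subset of $\omega$. If \eqref{positive} fails, some extension of $p$ forces that $\dot x$ is disjoint from a member of $\U$. Otherwise use Mode B. The condition $q$ forces $p\in\dot G_\gamma$, and it forces $u_n\in\dot x$ for every marked round $n$. By Proposition \ref{limit} it forces that $\dot x$ contains a member of $\U$. \qed

\section{The model.}\label{model}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\PP=\PP_{\omega_2}$. By Theorem \ref{pres}, $\PP$ is proper and $\omega^\omega$-bounding. It has the $\aleph_2$-c.c.\ by clause (2) and the usual $\Delta$-system argument, and it forces $\mathfrak c\leq\aleph_2$. By clause (3), $\U$ generates an ultrafilter $\U'$ in the extension $V[G]$.

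By properness no new reals appear at stages of uncountable cofinality, and all intermediate models satisfy $\mathsf{CH}$. The standard reflection argument therefore applies. For every ultrafilter $\W'$ in $V[G]$ there is a base $i$ such that $\W'\cap V[G_i]$ belongs to $V[G_i]$ and is the value of the name given by the $\diamondsuit(S)$-sequence at $i$.

Suppose towards a contradiction that $\U'\nleq_{RK}\W'$. Since $\U$ generates $\U'$, the ultrafilter $\W'$ avoids $\U$. Take $i$ as above. Then $\W'\cap V[G_i]$ avoids $\U$ in $V[G_i]$, so it equals $\W_i$.

Let $f=\langle f_\alpha:\alpha<\omega_1\rangle$ be the point added at stage $i+1$. For each $\alpha$ choose $A_\alpha\in\U$ with $f_\alpha^{-1}[A_\alpha]\notin\W'$. By the chain condition, the sequence $\vec A$ lies in an intermediate model. So some $\DD$-stage with base $i$ forces with $\DD(\vec A)$.

By clause (1) of Theorem \ref{pres}, each proper initial segment of $\vec A$ is refined by a function in $V$, obtained by intersecting the finitely many possible values at each argument. Let $y$ be the function added at this $\DD$-stage. By Lemma \ref{purpose}, for every $\alpha$ there is $B\in\W_i$ with
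\[B\setminus f_\alpha^{-1}[A_\alpha]\subseteq y^{-1}[Y_\alpha].\]
The set on the left is in $\W'$. So $y^{-1}[Y_\alpha]\in\W'$ for all $\alpha$, which means that $y(\W')=\U'$. This is a contradiction.

Thus $\U'$ is below every ultrafilter. In particular it is Rudin--Keisler minimal, that is, selective. It has $\aleph_1$ generators, so $\mathfrak c=\aleph_2$ by Proposition \ref{character}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Under $\mathsf{CH}$, statements (1) and (2) fail by Proposition \ref{character}. So does (3). Indeed, there are two non-isomorphic selective ultrafilters. The ultrapowers of the full structure by them have no nonstandard proper elementary submodels, and they are not isomorphic.

For the other direction, apply Theorem \ref{main} over $L$. Statement (1) is immediate. The extension has no measurable cardinals. So every non-principal ultrafilter on any set has a non-principal image on $\omega$, and (2) follows.

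For (3), let $M$ be a proper elementary extension of the full structure and let $w\in M$ be nonstandard. The sets whose interpretations in $M$ contain $w$ form an ultrafilter $\W$. Choose $g$ with $g(\W)=\U'$. Then $[h]\mapsto h^M(g^M(w))$ is an elementary embedding of the ultrapower by $\U'$ into $M$.
\end{proof}

\section{Remarks and questions.}

The function $y$ in the proof is in general far from finite-to-one, and this cannot be avoided. Our model satisfies $\mathfrak d=\aleph_1$, so it has an ultrafilter that is not nearly coherent with $\U'$. Such an ultrafilter maps onto $\U'$ only through functions that are not finite-to-one on any of its members.

The use of countable supports fixes the size of the continuum.

\begin{question}
Can the Rudin--Keisler order have a least element when $\mathfrak c>\aleph_2$? Can a least element have character larger than $\aleph_1$?
\end{question}

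We have not tried to control the P-points above $\U'$. Shelah \cite[XVIII.4]{PIF} has a model with a unique P-point.

\begin{question}
Can the least ultrafilter be, up to isomorphism, the only P-point?
\end{question}

The last question concerns Isbell's original request to count the Tukey types. Their number is $2^{\mathfrak c}$ under $\mathsf{CH}$ and $1$ in the models of \cite{CZ}. Our method does not decide whether it can lie in between.

\begin{question}
Is it consistent that there are exactly two Tukey types of ultrafilters on $\omega$?
\end{question}

\end{document}
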